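\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\MMS}{\mathrm{MMS}}
\newcommand{\GMMS}{\mathrm{GMMS}}
\newcommand{\APS}{\mathrm{APS}}
\newcommand{\EFX}{\mathrm{EFX}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{\bfseries Groupwise Maximin Fairness and Approximate Equilibria under Subadditive Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An allocation of indivisible goods satisfies the \emph{groupwise maximin share guarantee} ($\GMMS$) if every agent receives her maximin share within every group that contains her, computed over the goods that the group holds. Barman, Biswas, Krishnamurthy and Narahari introduced this notion, approximated it under additive valuations, and asked about more general valuations, such as submodular ones.

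We show that a constant-factor $\GMMS$ allocation exists in every instance with monotone \emph{subadditive} valuations. In fact, every such instance has an approximate competitive equilibrium from equal incomes: all goods are allocated, no budget is exceeded, and each agent obtains a constant fraction of the value of every bundle that costs less than her budget. The proof rounds a fractional market equilibrium by means of a new local lemma for monotone constraints, which places no bound on the dependency degree.

The constant for subadditive valuations is very small. By a separate argument we obtain the factor $1/6$ for XOS valuations, and a polynomial-time algorithm with factor $1/10$ for submodular valuations.
\end{abstract}

\section{Introduction}
A fairness notion for indivisible goods is useful to the extent that it can be guaranteed, at least approximately, for the preferences that agents have. A prominent notion is the \emph{maximin share} ($\MMS$) of Budish \cite{Bud}: the value that an agent secures by splitting the goods into $n$ bundles and taking the worst one.

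The maximin share ignores what the other agents actually receive. An agent can obtain it and still be treated very badly in comparison with a few of her peers. Barman et al.\ \cite{BBKN} therefore proposed the \emph{groupwise maximin share guarantee} ($\GMMS$), which requires the maximin guarantee inside every group of agents, with respect to the goods allocated to that group. They showed that an exact $\MMS$ allocation can be arbitrarily far from $\GMMS$, and that $1/2$-$\GMMS$ allocations exist under additive valuations. They left open what happens for more general valuations, and named submodular valuations in particular.

The guarantee of \cite{BBKN} and its later improvements bound envy and then average over the group. This approach fails as soon as goods can substitute for each other. Suppose that there are $n$ types of goods with $n$ copies each, and that every agent values a bundle at the number of types it contains. Giving agent $j$ all copies of type $j$ is envy free, yet each agent has value $1$ and maximin share $n$.

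Nor is it enough to approximate $\MMS$. A maximin share is fixed in advance, and an agent who has received it cannot be hurt by what happens to the other goods. Groupwise shares depend on the allocation. Repairing one group changes the shares in the groups that overlap it, and even handing out the leftover goods can destroy the guarantee.

We control all groups at once with \emph{prices}. If every allocated bundle fits in a unit budget, then any repartition of a group's goods has a part that fits in it too. Up to tie-breaking, it then suffices that each agent is nearly as happy as with any bundle she can afford. We show that such prices exist for all subadditive valuations.

\subsection{Our Contributions}
\begin{enumerate}
\item There is an absolute constant $\alpha_0>0$ such that every instance with subadditive valuations admits an $\alpha_0$-$\GMMS$ allocation (Theorem~\ref{thm:main}). To our knowledge, no constant was known even for submodular valuations. No factor above $1/2$ is possible \cite{GHSSY}, and without subadditivity no positive factor is possible.\footnote{Let one agent have positive value only for supersets of $\{1,2\}$ or $\{3,4\}$, and another only for supersets of $\{1,3\}$ or $\{2,4\}$.}
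\item The allocation is supported by item prices as an approximate competitive equilibrium from equal incomes that clears the market exactly (Definition~\ref{def:eq}). Hence it also gives each agent a constant fraction of her \emph{anyprice share} in every group (Proposition~\ref{prop:scale}).
\item We prove a local lemma in which each constraint may depend on all the variables, provided that it does so monotonically and is rarely violated under bounded load (Lemma~\ref{lem:local}). This is the main technical step.
\item For XOS valuations, $1/6$-$\GMMS$ allocations exist. For submodular valuations, a $1/10$-$\GMMS$ allocation can be found in polynomial time (Theorem~\ref{thm:xos}).
\end{enumerate}
Theorem~\ref{thm:main} is an existence result, and its constant is far too small to be of practical use. We do not improve the known factors for additive valuations.

\subsection{Related Work}
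For additive valuations, the factor $1/2$ of \cite{BBKN} was raised to $4/7$ in \cite{AMN,CKMS}, and to $(\sqrt5-1)/2$ by Amanatidis et al.\ \cite{AKMS}. Exact $\GMMS$ allocations exist for identical valuations, additive or not \cite{BBKN}.

Beyond additive valuations, work has concentrated on the single group of all agents. For submodular valuations, a $1/10$-$\MMS$ guarantee \cite{BK} was improved to $1/3$ \cite{GHSSY} and $10/27$ \cite{BUF}. For XOS valuations, Li and Sun \cite{LS} obtained $5/16$. For subadditive valuations, the published bounds went from $\Omega(1/\log m)$ \cite{GHSSY} to $\Omega(1/\log\log n)$ \cite{SS,Fei} and $\Omega(1/\log^* n)$ \cite{LS}. The anyprice share was introduced in \cite{BEF} and studied for these classes in \cite{FG}. The bound of \cite{LS} uses the fact that a random part of a maximin partition contains each good with probability $1/n$, so only the total amount of competition matters. In our setting an agent's good options may be concentrated on the holdings of a group of any size. This is the reason we need a local lemma.

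Budish \cite{Bud} obtained approximate equilibria in which bundles are optimal but the market clears only approximately. Exact equilibria with generic budgets are studied in \cite{BNT,Seg}. We keep exact feasibility and relax optimality.

We borrow several tools. Our fractional market is in the tradition of \cite{HZ,Bud}. The random bids of Lemma~\ref{lem:bids} are essentially those of Li and Sun \cite{LS}, who build on \cite{NPS}; see also \cite{FFGL}. We use the clustering of Bansal and Sviridenko \cite{BS} and a rounding theorem of Feige \cite{Fei}. The proof of the local lemma starts from the resampling table of Moser and Tardos \cite{MT}, but analyzes it differently.

\section{Preliminaries and Notation}
There are agents $[n]$ and goods $[m]$. Each valuation $v_i$ is monotone, has $v_i(\emptyset)=0$, and is \emph{subadditive}: $v_i(S\cup S')\le v_i(S)+v_i(S')$. We write $v_i(g)$ for $v_i(\{g\})$, and $p(S)=\sum_{g\in S}p_g$ for a vector $p$ indexed by goods. A valuation $v$ is \emph{XOS} if every set $S$ has a \emph{supporting vector} $w\ge0$, meaning that $w(S)=v(S)$ and $w(S')\le v(S')$ for all $S'\subseteq S$. Submodular valuations are XOS, since the marginal values along any ordering of $S$ form a supporting vector.

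Let $\Pi_k(S)$ be the set of partitions of $S$ into $k$ possibly empty parts. An \emph{allocation} is an element $\A=(A_1,\dots,A_n)$ of $\Pi_n([m])$. A \emph{partial allocation} may leave goods unassigned. For $J\subseteq[n]$ put $A_J=\bigcup_{j\in J}A_j$. The maximin share and the anyprice share of agent $i$, for goods $S$ and $k$ agents, are
\[
\mu_i^k(S)=\max_{(P_1,\dots,P_k)\in\Pi_k(S)}\ \min_j v_i(P_j),\qquad
\APS_i^k(S)=\min_{p\ge0}\ \max_{B\subseteq S:\ p(B)\le p(S)/k}v_i(B).
\]
Every partition has a part of price at most $p(S)/k$, so $\APS_i^k(S)\ge\mu_i^k(S)$.

\begin{definition}[Approximate $\GMMS$ \cite{BBKN}]
An allocation $\A$ is $\alpha$-$\GMMS$ if $v_i(A_i)\ge\alpha\,\mu_i^{|J|}(A_J)$ for all $J\subseteq[n]$ and all $i\in J$.
\end{definition}

\begin{definition}[Approximate Equilibrium]\label{def:eq}
Let $\alpha\in(0,1]$. An allocation $\A$ and prices $p\in\mathbb R^m_{\ge0}$ form an \emph{$\alpha$-equilibrium} if, for every agent $i$,
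\begin{enumerate}
\item[(i)] $p(A_i)\le1$, with equality only if $A_i$ is a single good; and
\item[(ii)] $v_i(A_i)\ge\alpha\, v_i(S)$ for every $S\subseteq[m]$ with $p(S)<1$.
\end{enumerate}
\end{definition}

The strict inequality in (ii) breaks ties. It is needed already for two agents and one good.

\section{Approximate Equilibria in the Scale of Fairness}
\begin{proposition}\label{prop:scale}
If $(\A,p)$ is an $\alpha$-equilibrium, then $v_i(A_i)\ge\alpha\,\APS_i^{|J|}(A_J)$ whenever $i\in J\subseteq[n]$. In particular, $\A$ is $\alpha$-$\GMMS$. It is also $\alpha$-$\EFX$, that is, $v_i(A_i)\ge\alpha\, v_i(A_j\setminus\{g\})$ for all $i,j$ and $g\in A_j$.
\end{proposition}
\begin{proof}
If $p(A_J)<|J|$, use the prices $p$ in the definition of $\APS$ and apply (ii). Otherwise every member of $J$ holds a single good, by (i). Price the good of $i$ at $0$ and the others at $1$. The budget $(|J|-1)/|J|$ then buys nothing outside $A_i$. The last claim holds because $p(A_j\setminus\{g\})<1$.
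\end{proof}

The following simple case will arise in both of our constructions.

\begin{lemma}\label{lem:singles}
Suppose that a partial allocation gives every agent exactly one good, and that the set $Q$ of unassigned goods satisfies $v_i(Q)\le\rho\, v_i(A_i)$ for all $i$. Then a $\frac1{\rho+1}$-equilibrium exists and can be found in polynomial time.
\end{lemma}
\begin{proof}
Rotate goods along envy cycles until some agent $j$ is unenvied \cite{LMMS}. No agent's value decreases. Give $Q$ to $j$, price her goods at $0$, and price all other goods at $1$. A set of price below $1$ is contained in $j$'s bundle, which any agent values at most $\rho+1$ times her own.
\end{proof}

\section{Approximate $\mathbf{GMMS}$ under Subadditive Valuations}

\begin{theorem}\label{thm:main}
There is an absolute constant $\alpha_0>0$ such that every instance with subadditive valuations admits an $\alpha_0$-equilibrium, and hence an $\alpha_0$-$\GMMS$ allocation.
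\end{theorem}

\noindent\textit{Proof outline.} We first find a fractional equilibrium in which each agent randomizes between picking one good and bidding on a set (Section~\ref{sec:market}). Frequently picked goods are then assigned by a matching, and the other choices are rounded with the local lemma (Section~\ref{sec:round}). Finally we distribute the leftover goods by price (Section~\ref{sec:complete}). The local lemma is proved in Section~\ref{sec:local}.

\subsection{Three Tools}

\begin{lemma}[Monotone Local Lemma]\label{lem:local}
There are absolute constants $\delta\in(0,1)$ and $D\ge1$ with the following property. Let $\Omega_1,\dots,\Omega_n$ be disjoint finite sets of \emph{options}, with probability distributions $\pi_1,\dots,\pi_n$, and let $\Omega$ be their union. Let $a_i(o)\ge0$ be given for $i\in[n]$ and $o\in\Omega$. For each $i$ and $B\subseteq\Omega$, let $F_i(B)\subseteq\Omega_i$ be a set of \emph{forbidden} options, with $F_i(B)\subseteq F_i(B')$ whenever $B\subseteq B'$. Suppose that
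\begin{enumerate}
\item[(L1)] $\sum_i a_i(o)\le1$ for every $o\in\Omega$;
\item[(L2)] $\sum_j\E_{o\sim\pi_j}[a_i(o)]\le1$ for every $i$;
\item[(L3)] $\pi_i(F_i(B))\le\delta$ whenever $\sum_{o\in B}a_i(o)\le D$.
\end{enumerate}
Then there are options $o_i\in\Omega_i$ such that $o_i\notin F_i(\{o_j:j\ne i\})$ for every $i$.
\end{lemma}

One should think of $a_i(o)$ as the load that option $o$ puts on $i$. For the rest of this section, fix
\[
L=12D/\delta,\qquad k=\lceil\log_2(3/\delta)\rceil,\qquad d=2^{\lceil\log_2(2kL+1)\rceil},\qquad K=6d.
\]

\begin{lemma}[cf.\ \cite{LS,NPS}]\label{lem:bids}
For every agent $i$ and set $S$ there is a finitely supported random \emph{bid} $b\in\mathbb R^m_{\ge0}$, positive exactly on $S$ and with $b(S)\le1$, such that for every fixed vector $P\ge0$ with $P(S)\le L$,
\[
\Pr\Big[v_i\big(\{g\in S:P_g\le2kL\,b_g\}\big)<\tfrac12v_i(S)\Big]\le\delta/3 .
\]
\end{lemma}
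\begin{proof}
Assume $s=|S|\ge1$, and consider the positive integer vectors on $S$ with sum at most $2s$. Say that $z$ \emph{beats} $z'$ if $v_i(\{g\in S:z_g\ge z'_g\})\ge v_i(S)/2$. By subadditivity, of any two vectors at least one beats the other. So a sample from any distribution beats an independent sample from that distribution with probability at least $1/2$. By the minimax theorem, some distribution beats every fixed vector with probability at least $1/2$.

Take $k$ independent samples from it, and let $b$ be their sum divided by $2sk$. Given $P$, put $z'_g=\lfloor sP_g/L\rfloor+1$, so that $z'(S)\le2s$. With probability at least $1-2^{-k}$ some sample $z$ beats $z'$. Finally, $z_g\ge z'_g$ implies $2kL\,b_g\ge Lz'_g/s\ge P_g$.
\end{proof}

\begin{lemma}[Feige \cite{Fei}]\label{lem:feige}
Let $d\ge2$ be a power of two, and let $T_1,\dots,T_n$ be sets such that each good lies in at most $d$ of them. If $v_i$ is subadditive and $v_i(g)\le\theta_i$ for all $g\in T_i$, then there are pairwise disjoint sets $A_i\subseteq T_i$ with $v_i(A_i)\ge\big(v_i(T_i)-(d-1)\theta_i\big)/d$ for all $i$.
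\end{lemma}

\subsection{Existence of a Fractional Equilibrium}\label{sec:market}
An agent can make two kinds of \emph{purchase}: she can \emph{pick} a good $g$, or \emph{bid on} a set $S$ using the random bid of Lemma~\ref{lem:bids}. A \emph{lottery} for agent $i$ assigns probabilities $y_{ig}$ and $x_{iS}$, of total $1$, to these purchases. Given lotteries, write
\[
y_g=\sum_iy_{ig},\qquad x_g=\sum_i\sum_{S\ni g}x_{iS},\qquad R=\{g:y_g=1\},
\]
and let $\beta_g$ be the expected total bid on $g$, which is a linear function of the $x_{iS}$.

\begin{lemma}\label{lem:market}
There are lotteries, prices $p\ge0$ and targets $t_i\ge0$ such that, for all $i$, $g$ and $S$:
\begin{enumerate}
\item[(M1)] $x_g\le1$, $y_g\le1$ and $p_g\ge Ly_g+\beta_g$.
\item[(M2)] If $y_{ig}>0$, then $v_i(g)\ge t_i/K$. If $x_{iS}>0$, then $v_i(S)\ge t_i$ and $p(S)\le1$.
\item[(M3)] If $g\notin R$, then $v_i(g)\le t_i/K$. If $p(S)<1$, then $v_i(S)\le t_i$.
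\item[(M4)] $p([m]\setminus R)\le L(n-|R|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{state} consists of lotteries and two vectors $q,r\in[0,2]^m$. In a given state put $p_g=Ly_g+\beta_g+q_g$. Picking $g$ has cost $r_g$ and utility $Kv_i(g)$. Bidding on $S$ has cost $p(S)$ and utility $v_i(S)$. Let $t_i$ be the largest utility to $i$ of a purchase of cost strictly below $1$; bidding on $\emptyset$ is one such purchase. A purchase is \emph{acceptable} to $i$ if its cost is at most $1$ and its utility is at least $t_i$. Costs are continuous in the state, so $t_i$ is lower semicontinuous. Hence each purchase is acceptable on a closed set of states.

Map a state to the set of all states $(x',y',q',r')$ in which the lotteries use only currently acceptable purchases, $q'_g$ maximizes $q'_g(x_g-1)$, and $r'_g$ maximizes $r'_g(y_g-1)$. This correspondence has nonempty convex values and a closed graph. Kakutani's theorem gives a fixed point.

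At the fixed point, $x_g>1$ would force $q_g=2$ and hence $x_g=0$. Likewise $y_g>1$ is impossible. This gives (M1), and (M2) is acceptability. If $g\notin R$ then $r_g=0$, so (M3) follows from the definition of $t_i$. For (M4), let $X=\sum_{i,S}x_{iS}=n-y([m])$. Then $\beta([m])\le X$. Since $q_g>0$ only if $x_g=1$, we also have $q([m])=\sum_{i,S}x_{iS}\,q(S)\le X$. Therefore
\[
p([m]\setminus R)\le L\big(y([m])-|R|\big)+2X\le L(n-|R|).\qedhere
\]
\end{proof}

\subsection{Rounding the Equilibrium}\label{sec:round}
Call a good \emph{expensive} if $y_g>1/L$, and \emph{cheap} otherwise. The goods in $R$ are expensive. By (M1) and (M2), a set $S$ with $x_{iS}>0$ contains only cheap goods. Let $\mathcal H$ be the bipartite graph that joins agent $i$ to an expensive good $g$ when $y_{ig}>0$. Let $z_i$ be the probability that agent $i$ bids on a set or picks a cheap good.

\begin{lemma}[cf.\ \cite{BS}]\label{lem:clusters}
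There is a collection of disjoint sets of agents, called \emph{clusters}, such that $z(c):=\sum_{i\in c}z_i\ge1/2$ for each cluster $c$, and the following holds. However one agent is selected from each cluster, $\mathcal H$ has a matching that covers $R$ and all unselected agents.
\end{lemma}
\begin{proof}
Weight the edges of $\mathcal H$ by $y_{ig}$. By shifting weight alternately around cycles, we can make the support a forest without changing the total weight at any vertex. Root each tree at an agent. Delete every edge of weight at most $1/2$ that joins a good to one of its children. Each good keeps its parent and at most one child. Each resulting tree is rooted at an agent. Among its agents only the root may have lost an edge, and she has lost weight at most $1/2$.

Consider one such tree, with $s$ agents. If some good is a leaf, re-root the tree there and match every agent to her parent. Otherwise the tree has exactly $s-1$ goods, and we declare its agents to be a cluster $c$. Then $s-z(c)\le(s-1)+1/2$, so $z(c)\ge1/2$. Re-rooting at the selected agent, we can match every other agent to her parent.

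Thus some matching covers all unselected agents. Some matching covers $R$, by Hall's theorem, because goods of $R$ have total weight $1$ and agents have total weight at most $1$. By the Mendelsohn--Dulmage theorem \cite{MD}, a single matching covers both sets.
\end{proof}

\begin{lemma}\label{lem:round}
There is a partial allocation such that $v_i(A_i)\ge t_i/K$ for every $i$, every good of $R$ forms a bundle by itself, and every bundle either is a single good or has $p(A_i)\le1$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:local} with the clusters as indices. The options of a cluster $c$ are
\begin{itemize}
\item the \emph{picks} $(i,g)$ with $i\in c$ and $g$ cheap, of probability $y_{ig}/z(c)$;
\item the \emph{bids} $(i,S,b)$ with $i\in c$, of probability $x_{iS}\Pr[b]/z(c)$, where $\Pr[b]$ is given by Lemma~\ref{lem:bids}.
\end{itemize}
Options of probability zero are omitted. Let $\xi_{cg}$ be the probability that $c$ bids on a set containing $g$, and let $\eta_{cg}$ be the probability that $c$ picks $g$. Then $\sum_c\xi_{cg}\le2$ and $\sum_c\eta_{cg}\le2y_g$. For every cluster $c$ and every option, of any cluster, define
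\[
a_c(i,S,b)=\tfrac14\sum_gb_g\,\xi_{cg},\qquad a_c(i,g)=\tfrac14(\xi_{cg}+L\eta_{cg}).
\]
Condition (L1) holds since $b(S)\le1$, and since $Ly_g\le1$ for cheap goods. The sum in (L2) is at most
\[
\tfrac12\sum_g(\beta_g+y_g)\,\xi_{cg}+\tfrac12\sum_gLy_g\,\eta_{cg}
\le\tfrac12\sum_gp_g\,\xi_{cg}+\tfrac12\sum_g\eta_{cg}\le1,
\]
because all bids are on sets of price at most $1$.

For a set $B$ of options, let $P^B$ be the sum of its bid vectors and $\Gamma^B$ the set of goods that it picks. We let $B$ forbid a pick $(i,g)$ if $g\in\Gamma^B$. We let it forbid a bid $(i,S,b)$ if
\[
|S\cap\Gamma^B|>L\qquad\text{or}\qquad v_i\big(\{g\in S:P^B_g\le2kL\,b_g\}\big)<\tfrac12v_i(S).
\]
This is monotone in $B$. Suppose that $\sum_{o\in B}a_c(o)\le D$. Then
\[
\sum_gP^B_g\,\xi_{cg}+\sum_{g\in\Gamma^B}\xi_{cg}+L\sum_{g\in\Gamma^B}\eta_{cg}\le4D=L\delta/3 .
\]
So the forbidden picks of $c$ have probability at most $\delta/3$. By Markov's inequality, its bids with $P^B(S)+|S\cap\Gamma^B|>L$ have probability at most $\delta/3$. By Lemma~\ref{lem:bids}, its other forbidden bids have probability at most $\delta/3$. This proves (L3).

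Lemma~\ref{lem:local} now gives one option per cluster, none of them forbidden by the others. Select the agents named in these options. The picked goods are distinct. For a chosen bid $(i,S,b)$, let $B$ be the set of the other chosen options and put
\[
T_i=\{g\in S\setminus\Gamma^B:P^B_g\le2kL\,b_g\}.
\]
If $g\in T_i$, then $b_g$ is positive and is at least a $1/(2kL+1)$ fraction of the total bid on $g$. So each good lies in at most $d$ of the sets $T_i$. The goods of $S$ are cheap, so each is worth at most $t_i/K$ to $i$ by (M3). Hence $v_i(T_i)\ge t_i/2-Lt_i/K$. Lemma~\ref{lem:feige} gives disjoint subsets of the $T_i$ of value at least
\[
\frac{t_i}{2d}-\frac{Lt_i}{dK}-\frac{t_i}K\ \ge\ \frac{3t_i}K-\frac{t_i}K-\frac{t_i}K=\frac{t_i}K .
\]

Take the matching of Lemma~\ref{lem:clusters}, and give each matched agent just her matched good. Every unmatched agent is selected, and receives her picked good or her subset of $T_i$. These bundles consist of cheap goods, so they avoid the matched goods. The remaining claims follow from (M2).
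\end{proof}

\subsection{Completing the Allocation}\label{sec:complete}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the partial allocation of Lemma~\ref{lem:round}, and let $\alpha_0=1/(K(2L+5))$. If $|R|=n$, then every agent holds one good, and the set of unassigned goods has price $0$ by (M4). By (M3) it is worth at most $t_i\le Kv_i(A_i)$ to agent $i$, so Lemma~\ref{lem:singles} applies.

Otherwise, put $\hat p_g=\min\{p_g,1\}$ and consider the $n-|R|$ agents who hold no good of $R$. Their bundles have $\hat p$-price at most $1$. Give the unassigned goods, one at a time, to whichever of these agents has the cheapest bundle. By (M4), that bundle costs at most $L$ before the addition. So in the end each of these bundles costs at most $L+1$.

Define $p^*_g=1$ for $g\in R$ and $p^*_g=\hat p_g/(L+2)$ otherwise. Condition (i) of Definition~\ref{def:eq} holds. For (ii), let $p^*(S)<1$. Then $S\cap R=\emptyset$ and $\hat p(S)<L+2$. Partition $S$ into as few parts as possible, each of which is a single good or has $\hat p$-price below $1$. Any two parts together cost at least $1$, so there are at most $2L+5$ parts. A part of $\hat p$-price below $1$ also has $p$-price below $1$. By (M3), every part is therefore worth at most $t_i$ to agent $i$. Hence $v_i(S)\le(2L+5)t_i\le v_i(A_i)/\alpha_0$.
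\end{proof}

\section{Proof of the Monotone Local Lemma}\label{sec:local}
Notation in this section is independent of the previous one, apart from that of Lemma~\ref{lem:local}. We call the indices $i\in[n]$ agents.

We resample forbidden options and show that this cannot always go on for $T$ draws, when $T$ is large. If we knew in advance which draws are present at each failure, then each failure would cost a factor $\delta$ in probability. However, there can be about $n^T$ ways to interleave the draws, which is too many for a union bound. By monotonicity it suffices to know a \emph{superset} of the draws present, as long as its load is small. We show that $e^{O(T)}$ guesses are enough to find such supersets.

\subsection{Approximate Descriptions of Linear Orders}
A \emph{description} on a finite set is a set of statements of the form $x\prec y$. It is \emph{valid} for a linear order if all its statements hold. A pair $\{x,y\}$ is \emph{undecided} if the description contains neither $x\prec y$ nor $y\prec x$.

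\begin{lemma}\label{lem:orders}
There is an absolute constant $C\ge2$ with the following property. For any nonnegative weights, of total $W$, on the pairs of an $N$-element set, there is a family of at most $C^N$ descriptions such that every linear order has a valid member whose undecided pairs weigh at most $W/8$.
\end{lemma}
\begin{proof}
Put $k_t=\lceil64(N/t)^3\rceil$, $\varepsilon_1=0$, and $\varepsilon_t=(1+2/t)\varepsilon_{t-1}+4/(tk_t)$. We prove the following by induction on $t\le N$. For any weights $w$ of total $W$ on $t$ elements, there is a \emph{random} family of at most $\prod_{s=2}^t(k_s+1)^2$ descriptions such that each fixed order always has a valid member, and the least undecided weight of a valid member has expectation at most $\varepsilon_tW$. For $t=1$ take the empty description.

For $t\ge2$, choose an element $v$ whose pairs have total weight $\Delta\le2W/t$. If $\Delta=0$, delete $v$ and use induction. Otherwise draw $k_t$ independent samples from the other elements, choosing $z$ with probability $w(v,z)/\Delta$. Consider every pair $(x,y)$ in which $x$ is a sample or $-\infty$, and $y$ is a sample or $+\infty$. For each such pair, do the following.
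\begin{itemize}
\item Delete $v$. For every remaining $z$, add $w(v,z)$ to the weights of both $\{z,x\}$ and $\{z,y\}$, ignoring pairs with an infinite or repeated entry. The new total is at most $W+\Delta\le(1+2/t)W$.
\item Draw a family for the new weights by induction. In each member, add $z\prec v$ if $z=x$ or the member contains $z\prec x$. Add $v\prec z$ if $z=y$ or the member contains $y\prec z$.
\end{itemize}
Our family is the union of these at most $(k_t+1)^2$ families.

Fix an order. Let $x$ and $y$ be the nearest samples below and above $v$, infinite if there is none. For this pair, valid descriptions extend to valid descriptions. If $\{v,z\}$ is undecided, then either $z$ lies strictly between $x$ and $y$, or $w(v,z)$ was added to a pair that is undecided. One further independent sample lies strictly between $x$ and $y$ only if, among all $k_t+1$ samples, it is the unique nearest to $v$ from below or from above. By symmetry this has probability at most $2/(k_t+1)$. So the expected undecided weight is at most $2\Delta/k_t+\varepsilon_{t-1}(1+2/t)W\le\varepsilon_tW$. This completes the induction.

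Solving the recurrence gives
\[
\varepsilon_N=\sum_{t=2}^N\frac4{tk_t}\cdot\frac{(N+1)(N+2)}{(t+1)(t+2)}\le\sum_{t=2}^N\frac{4N^2}{t^3k_t}\le\frac1{16}.
\]
The family has at most $\prod_{t=1}^N66^2(N/t)^6\le(66^2e^6)^N$ members. By Markov's inequality it serves any fixed order with probability at least $1/2$. Since $N!<2^{N^2}$, the union of $N^2$ independent copies serves all orders with positive probability.
\end{proof}

Put $C_0=2\ln C$.

\begin{lemma}\label{lem:intervals}
For any nonnegative weights of total $W$ on $[N]\times[N]$, there is a family of at most $e^{C_0N}$ subsets of $[N]\times[N]$ with the following property. For any nonempty integer intervals $I_1,\dots,I_N$, some member contains every pair $(x,y)$ with $I_x\cap I_y\ne\emptyset$, and its other pairs weigh at most $W/4$.
\end{lemma}
\begin{proof}
Take symbols $l_x,r_x$ for the endpoints of $I_x$. Put the weight of $(x,y)$ on both $\{r_x,l_y\}$ and $\{r_y,l_x\}$, and apply Lemma~\ref{lem:orders} to the $2N$ symbols. For each description, form the set of pairs $(x,y)$ for which it contains neither $r_x\prec l_y$ nor $r_y\prec l_x$. Given the intervals, order their endpoints, with left endpoints first in case of ties. A valid description retains all intersecting pairs. It retains a disjoint pair only if one of the two endpoint pairs is undecided. For a suitable valid description these weigh at most $2W/8$.
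\end{proof}

\subsection{The Cost of Many Failures}
The next lemma bounds the probability of a sequence of failures without a union bound over their order.

\begin{lemma}\label{lem:explore}
Let $(X_e)_{e\in Z}$ be finitely many independent variables with finitely supported laws $\pi_e$, and let $\delta\in(0,1)$. For $e\in Z$ and $Y\subseteq Z\setminus\{e\}$, let $K_e(Y)$ be a set of values determined by $(X_u)_{u\in Y}$, with $K_e(Y)\subseteq K_e(Y')$ whenever $Y\subseteq Y'$. Then the probability that both of the following hold is at most $\delta^{|Z|}$:
\begin{enumerate}
\item[(a)] $\pi_e(K_e(Z\setminus\{e\}))\le\delta$ for every $e$;
\item[(b)] $Z$ has an ordering in which $X_e\in K_e(\{u:u\text{ precedes }e\})$ for every $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Maintain a set $Y$ of revealed indices and, for each $e\notin Y$, a set $E_e\subseteq K_e(Y)$ known not to contain $X_e$. Initially all these sets are empty. While some $e\notin Y$ has $K_e(Y)\ne E_e$ and $\pi_e(K_e(Y))\le\delta$, take the first such $e$ and test whether $X_e\in K_e(Y)$. If so, reveal $X_e$ and add $e$ to $Y$. If not, set $E_e=K_e(Y)$. The procedure stops after a bounded number of tests. Given the history, the unrevealed variables are independent, and each $X_e$ is conditioned only on avoiding $E_e$.

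Let $M=\prod_{e\notin Y}\frac{\delta-\pi_e(E_e)}{1-\pi_e(E_e)}$. In a test of $e$, put $q=\pi_e(E_e)$ and $q'=\pi_e(K_e(Y))$. The expected new value of the factor of $e$ is
\[
\frac{q'-q}{1-q}\cdot1+\frac{1-q'}{1-q}\cdot\frac{\delta-q'}{1-q'}=\frac{\delta-q}{1-q}.
\]
So $M$ is a nonnegative martingale with initial value $\delta^{|Z|}$.

Suppose that (a) and (b) hold and $Y\ne Z$. The first $e\notin Y$ in the ordering of (b) has $X_e\in K_e(Y)\setminus E_e$ and $\pi_e(K_e(Y))\le\delta$, so the procedure continues. Hence it ends with $Y=Z$ and $M=1$. This happens with probability at most $\delta^{|Z|}$.
\end{proof}

\subsection{The Resampling Process}
\begin{proof}[Proof of Lemma~\ref{lem:local}]
Put
\[
C_1=3C_0+7,\quad H=e^{8C_1},\quad D=12H,\quad C_2=3+C_0(2C_1+7),\quad\delta=e^{-2(C_2+1)}.
\]
Suppose that the required options do not exist. Choose an integer $T$ so large that $h=\lceil\log_2(T+1)\rceil$ satisfies $nh\le T/8$.

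A \emph{draw} is a pair $u=(j,s)$ with $j\in[n]$ and $s\ge1$, and its agent is $\iota(u)=j$. The draws have independent values $X_u\sim\pi_{\iota(u)}$. Each agent $j$ has a \emph{current} draw, initially $(j,1)$. Each draw has an \emph{exposure}, initially $0$. One step of the process is as follows.
\begin{itemize}
\item If some current draw has exposure above $H$, then the first such draw \emph{expires}.
\item Otherwise, let $i$ be the first agent whose current value is forbidden by the set of the other current values. She exists by assumption. Her draw \emph{fails}, and the exposure of every current draw $u$ increases by $a_i(X_u)$.
\end{itemize}
The draw $(j,s)$ that expired or failed is then replaced by $(j,s+1)$. By (L1), no exposure ever exceeds $H+1$.

Run $T-n$ steps, and append one idle step. Let $\kappa_j\ge1$ be the number of draws used by agent $j$. The vector $\kappa$ determines the set $V$ of the $T$ draws used, and it has at most $2^T$ possible values. The \emph{lifetime} $I_u$ of $u\in V$ is the set of steps at whose start $u$ is current. The lifetimes of one agent's draws are disjoint nonempty intervals. Let $\Phi\subseteq V$ be the set of failed draws. Call $(u,e)\in V\times\Phi$ \emph{concurrent} if $e$ fails at a step in $I_u$.

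\medskip\noindent\emph{Step 1: covering the concurrent pairs with small expected load.}
Put $\bar a_{ij}=\E_{o\sim\pi_j}[a_i(o)]$. By (L1) and (L2), all row sums and column sums of $\bar a$ are at most $1$. Give a pair $(u,e)\in V\times V$ the weight $\bar a_{\iota(e)\iota(u)}$. We construct a family $\mathcal G$, depending only on $\kappa$, of at most $e^{3C_0T}$ subsets of $V\times V$. Each member will weigh at most $5T$, and for every run with counts $\kappa$ some member will contain all concurrent pairs.

Start with $V\times V$ and prune it in rounds $r=h-1,\dots,0$. In round $r$, cut each agent's draws into consecutive \emph{blocks} of size $2^r$, the last possibly smaller. Weight an ordered pair of blocks by the total weight of the surviving pairs between them. Choose a member of the family that Lemma~\ref{lem:intervals} provides for these weights, and keep only those pairs whose pair of blocks belongs to it. There are at most $\sum_{r<h}(T/2^r+n)\le3T$ blocks over all rounds. So there are at most $e^{3C_0T}$ sequences of choices. Let $\mathcal G$ consist of the outcomes of weight at most $5T$.

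Given a run, associate with each block the union of its lifetimes, which is an interval. In every round make the choice that Lemma~\ref{lem:intervals} guarantees for these intervals. No concurrent pair is removed. If a block of $i$ and a block of $j$ intersect, charge this pair of blocks to one that ends first. For fixed $i\ne j$, each block is charged at most once. For $i=j$, a block intersects only itself. So intersecting blocks carry weight at most
\[
\sum_{i,j}\bar a_{ij}\,2^r(\kappa_i+\kappa_j)\le2^{r+1}T .
\]
The weight $W_r$ that survives round $r$ thus satisfies $W_r\le2^{r+1}T+W_{r+1}/4$, where $W_h\le T^2$. Hence $W_0\le4T+1\le5T$, as required.

\medskip\noindent\emph{Step 2: few draws have large actual load.}
From now on, give $(u,e)$ its \emph{actual} weight $a_{\iota(e)}(X_u)$. For $G\in\mathcal G$ put
\[
\sigma_u=\sum_{e:(u,e)\in G}a_{\iota(e)}(X_u).
\]
For fixed $\kappa$ and $G$, the variables $\sigma_u$ are independent and their expectations sum to at most $5T$. So $\E\prod_u(1+\sigma_u)\le e^{5T}$. By Markov's inequality and a union bound, outside an event of probability at most $2^Te^{(3C_0+5-C_1)T}\le e^{-T}$ we have
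\begin{equation}\label{eq:log}
\sum_{u\in V}\ln(1+\sigma_u)\le C_1T\qquad\text{for all $\kappa$ and all $G\in\mathcal G$.}
\end{equation}
Consider a run in which \eqref{eq:log} holds, and let $G\in\mathcal G$ contain its concurrent pairs. The set $U=\{u\in V:\sigma_u>H\}$ has size at most $T/8$. The exposure of $u$ is at most $\sigma_u$, so every expired draw lies in $U$.

\medskip\noindent\emph{Step 3: reducing the load of the draws in $U$.}
We construct a family $\mathcal G'$ of at most $e^{C_0(2C_1+4)T}$ subsets of $G\cap(V\times\Phi)$. It will depend only on $\kappa,G,\Phi,U$ and the values $(X_u)_{u\in U}$. Some member will contain all concurrent pairs and have actual weight at most $3HT$.

Let $U_r=\{u\in U:\sigma_u>2^r\}$. Then $U_0=U$, and $U_h=\emptyset$ since $\sigma_u\le T$. Start with $G\cap(V\times\Phi)$ and prune in rounds $r=h-1,\dots,0$. In round $r$, cut each agent's \emph{failed} draws into consecutive blocks of size $2^r$, the last possibly smaller. Apply Lemma~\ref{lem:intervals} with one index for each draw in $U_r$ and one for each block. The weight from $u\in U_r$ to a block is the actual weight of the surviving pairs $(u,e)$ with $e$ in that block, and all other weights are $0$. Choose a member of the resulting family and prune these pairs as in Step 1. Pairs with $u\notin U_r$ are left alone.

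By \eqref{eq:log}, $\sum_r|U_r|\le\sum_{u\in U}(1+\log_2\sigma_u)\le(2C_1+1)T$. There are at most $3T$ blocks. So the family $\mathcal G'$ of all outcomes has the stated size.

Given the run, associate with $u$ its lifetime, and with a block the smallest interval that contains its failure steps. Make the choices that Lemma~\ref{lem:intervals} guarantees. Again no concurrent pair is removed. Among the blocks of one agent that meet $I_u$, all but at most two lie inside $I_u$. The blocks inside $I_u$, over all agents, receive from $u$ a weight of at most its final exposure, which is at most $H+1$. The other blocks that meet $I_u$ receive at most $2^{r+1}$, by (L1). A draw $u\in U_r\setminus U_{r+1}$ enters round $r$ with weight at most $\sigma_u\le2^{r+1}$. So the weight $W'_r$ of the pairs with $u\in U_r$ that survive round $r$ satisfies
\[
W'_r\le(H+1+2^{r+1})T+\tfrac14\big(W'_{r+1}+2^{r+1}T\big),\qquad W'_h=0 .
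\]
Hence $W'_0\le\frac43(H+1)T+6T\le2HT$. The pairs with $u\notin U$ weigh at most $HT$. We obtain $G'\in\mathcal G'$ of actual weight at most $3HT$.

\medskip\noindent\emph{Step 4: the run is improbable.}
Let $Z$ be the set of draws $e\in\Phi\setminus U$ with
\[
\sum_{u:(u,e)\in G'}a_{\iota(e)}(X_u)\le D .
\]
At most $3HT/D=T/4$ failed draws violate this inequality. Every draw outside $\Phi\cup U$ is one of the $n$ final draws. Hence $|Z|\ge T-n-T/8-T/4\ge T/2$. For $e\in Z$ and $Y\subseteq Z\setminus\{e\}$, put
\[
K_e(Y)=F_{\iota(e)}\big(\{X_u:(u,e)\in G',\ u\in(V\setminus Z)\cup Y\}\big).
\]
Condition (a) of Lemma~\ref{lem:explore} holds by (L3). For (b), order $Z$ by decreasing failure time. When $e$ fails, every other current draw $u$ has $(u,e)\in G'$, and either lies outside $Z$ or fails later than $e$. So (b) follows from the monotonicity of $F_{\iota(e)}$.

We have shown that whenever \eqref{eq:log} holds, conditions (a) and (b) hold for some choice of $\kappa$, $G$, $\Phi$, $U$, $Z$ and $G'$, where $Z\subseteq\Phi\setminus U$ and $|Z|\ge T/2$. There are at most $2^T\cdot e^{3C_0T}\cdot8^T$ choices of $(\kappa,G,\Phi,U,Z)$. Fix one, without reference to any run, and condition on $(X_u)_{u\in V\setminus Z}$. Since $U\cap Z=\emptyset$, this determines $\mathcal G'$. (We take $\mathcal G'=\emptyset$ if $\sum_{u\in U}\ln(1+\sigma_u)>C_1T$.) The variables indexed by $Z$ remain independent, with their original laws. For each $G'\in\mathcal G'$, Lemma~\ref{lem:explore} bounds the probability of (a) and (b) by $\delta^{T/2}$. Altogether,
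\[
1\le e^{-T}+e^{C_2T}\delta^{T/2}=2e^{-T},
\]
which is a contradiction.
\end{proof}

\section{Explicit Guarantees in Restricted Settings}
For XOS valuations, prices can be read off from supporting vectors, and a much simpler argument is available. We use Nash welfare (see \cite{CKMPSW}), modified by a bonus for holding a single good.

\begin{theorem}\label{thm:xos}
Every instance with XOS valuations admits a $1/6$-equilibrium, and hence a $1/6$-$\GMMS$ allocation. For integer-valued submodular valuations given by value oracles, a $1/10$-$\GMMS$ allocation can be found in time polynomial in $n$, $m$ and the bit length of the values.
\end{theorem}
\begin{proof}
Define the \emph{score} $f_i(S)=\frac43v_i(S)$ if $|S|=1$, and $f_i(S)=v_i(S)$ otherwise. Rank partial allocations first by the number of positive scores, and then by their product. For $\gamma\ge1$, a \emph{$\gamma$-improvement} either raises this number, or preserves it and multiplies the product by more than $\gamma$.

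Any partial allocation can be \emph{trimmed} without lowering its rank: empty each bundle of value $0$, and replace a bundle by one of its goods if that good has more than $3/4$ of its value. In a trimmed partial allocation, let $R$ be the set of goods that form singleton bundles, and let $Q$ be the set of unassigned goods. Price $Q$ at $0$. If $|A_j|\ge2$, take a supporting vector $w$ of $A_j$ and put $p_g=w_g/v_j(A_j)$ for $g\in A_j$. Then $p(A_j)=1$, and all prices are at most $3/4$.

\medskip\noindent\emph{Claim.} If $S\cap R=\emptyset$, $p(S)\le1$ and $v_i(S)>6\gamma\,v_i(A_i)$, then a $\gamma$-improvement can be found in polynomial time from $S$.

\smallskip
Let $S'\subseteq S$ with $p(S')<1$. Give $S'$ to $i$ in place of $A_i$, removing its goods from the other bundles. Each other agent $j$ keeps at least a $1-p(S'\cap A_j)$ fraction of her score. The product of these fractions is at least $1-p(S')>0$. Put $u=\gamma\, v_i(A_i)$. If the move is not a $\gamma$-improvement, then $(1-p(S'))f_i(S')\le\gamma f_i(A_i)\le\frac43u$. Thus
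\begin{equation}\label{eq:xos}
v_i(S')\le\frac{4u}{3(1-p(S'))},\qquad\text{and}\qquad v_i(S')\le\frac u{1-p(S')}\ \text{ if }|S'|=1 .
\end{equation}
We split $S$ into two parts and try this move with each. If $S$ has a good of price above $2/3$, use this good and the rest. If both moves fail, then \eqref{eq:xos} gives $v_i(S)\le4u+2u$. Otherwise, let the first part be a good of price at least $1/3$ if there is one. If there is none, collect goods until their price reaches $1/3$ or $S$ is exhausted. The two parts cost at most $\theta$ and $1-\theta$ for some $\theta\in[1/3,2/3]$. If both moves fail, then $v_i(S)\le\frac43u\big(\frac1{1-\theta}+\frac1\theta\big)\le6u$. In either case this contradicts $v_i(S)>6u$, and the claim follows.

\medskip
Now take a trimmed partial allocation of maximum rank. Suppose that all its bundles are singletons. Then $v_i(Q)\le2v_i(A_i)$ for all $i$, since otherwise exchanging $A_i$ for $Q$ is a $\frac32$-improvement. Lemma~\ref{lem:singles} gives a $1/3$-equilibrium.

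Otherwise, give $Q$ to an agent whose bundle is not a singleton. Multiply all prices by $1-\varepsilon$, and price the goods of $R$ at $1$. Condition (i) of Definition~\ref{def:eq} holds. For small enough $\varepsilon>0$, every set of new price below $1$ avoids $R$ and has old price at most $1$. The claim with $\gamma=1$ gives (ii) with $\alpha=1/6$.

For the algorithm, start from the empty partial allocation, trim after each move, and use $\gamma=1.05$. If all bundles are singletons, either make the exchange above or finish by Lemma~\ref{lem:singles}. Otherwise, for each $i$, use Sviridenko's algorithm \cite{Svi} to maximize $v_i(S)$ within a factor $1-1/e$, subject to $S\cap R=\emptyset$ and $p(S)\le1$. If some set found has $v_i(S)>6\gamma\,v_i(A_i)$, apply the claim. If none does, finish as in the previous paragraph, with $\alpha=(1-1/e)/6.3>1/10$. If $v_{\max}\ge1$ bounds the values, then the product always lies between $1$ and $(2v_{\max})^n$. So there are $O(n^2\log(2v_{\max}))$ moves.
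\end{proof}

\section{Conclusion and Future Work}
We showed that groupwise maximin fairness can be achieved within a constant factor for all subadditive valuations, and that one vector of item prices certifies the guarantee for all groups at once. This answers the question of \cite{BBKN} about general valuations, up to the value of the constant.

The best constant remains open, and our proof leaves a very large gap to the upper bound of $1/2$. It would also be interesting to find the allocation of Theorem~\ref{thm:main} with polynomially many demand queries. Finally, conditions (L1) and (L2) reflect the equality of the budgets. We do not know whether approximate equilibria exist for subadditive agents with arbitrary entitlements.

\end{document}
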